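\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title[Global minimization and collapse]{Global minimization of curvature norms and collapse of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
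We study the infimum of the scale-invariant norms of curvature on closed simply connected manifolds of odd dimension $n \geq 5$. We show that every such manifold is rationally homotopy equivalent, by a map preserving the stable tangent bundle, to one which collapses in volume with bounded sectional curvature. Thus no positive lower bound for any of these norms can be deduced from the rational homotopy type and the Pontryagin classes. We also show that the manifold itself collapses if $n = 5$, or if it bounds a handlebody with no handles above the middle dimension. In particular, the minimal volume vanishes for all simply connected Stein fillable manifolds, and for all simply connected $7$-manifolds with torsion-free second homology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Curvature norms}
For a closed manifold $M$ of dimension $n$ and $1 \leq p \leq \infty$, put
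\begin{align}
\cR_p(M) = \inf_g \ Vol(g)^{\frac{2}{n} - \frac{1}{p}} \, \| Rm_g \|_{L^p}.
\end{align}
The functional on the right is scale-invariant, and $\cR_p$ is nondecreasing in $p$. The strongest vanishing statement is therefore $\cR_\infty(M) = 0$. This is equivalent to the vanishing of Gromov's minimal volume \cite{Gromov},
\begin{align}
\MinVol(M) = \inf \{ Vol(g) \ : \ |sec_g| \leq 1 \}.
\end{align}

Gursky and Viaclovsky \cite{GV} proved that many Einstein metrics are strict local minimizers of quadratic curvature functionals, and hence of the corresponding $L^{n/2}$-norms. This article concerns the global problem. For $p < n/2$ the infimum is zero on every manifold, for reasons of scaling. For $p \geq n/2$, Chern-Weil theory bounds $\cR_p$ from below in terms of the Euler and Pontryagin numbers. In odd dimensions there are no such numbers, and the known lower bounds, such as the one given by the simplicial volume, come from the fundamental group. Paternain and Petean \cite{PP1} raised the possibility that every closed simply connected manifold of odd dimension $n \geq 5$ carries a polarized $\mathcal{F}$-structure, and so has zero minimal volume.

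\subsection{Rational homotopy types}
Our main result is that this is true up to rational homotopy equivalence, in every odd dimension.

\begin{theorem} \label{Main}
Let $M$ be a closed simply connected manifold of dimension $n = 2m+1 \geq 5$. Then there are a closed simply connected $n$-manifold $M'$ and a map $f : M' \to M$ such that

\noindent $(i)$ $\MinVol(M') = 0$;

\noindent $(ii)$ $f$ is an $(m-1)$-connected rational homotopy equivalence;

\noindent $(iii)$ $TM'$ is stably isomorphic to $f^*TM$.
\end{theorem}

By the realization theorem of Sullivan and Barge \cite[Theorem 13.2]{Sullivan}, \cite{Barge}, any simply connected rational homotopy type satisfying Poincar\'e duality in odd dimension $n \geq 5$ contains a closed simply connected manifold, with arbitrarily prescribed rational Pontryagin classes. Consequently:

\begin{corollary}
Every simply connected rational Poincar\'e duality space of odd dimension $n \geq 5$, with any choice of rational Pontryagin classes, is realized by a closed simply connected manifold of zero minimal volume.
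\end{corollary}

\subsection{Surgery and handlebodies}
It is not known whether collapse is preserved by surgery in codimension at least three; see the questions in \cite{PP2}. The proof of Theorem \ref{Main} depends on the following case, in which the surgeries need not be equivariant and the fundamental group is arbitrary.

\begin{theorem} \label{Sub}
Let $X$ be a closed manifold of dimension $2m+1$ with a free circle action. If $M$ is obtained from $X$ by a finite sequence of surgeries on spheres of dimension at most $m-1$, then $\MinVol(M) = 0$.
\end{theorem}

For boundaries of handlebodies we can include the middle dimension.

\begin{theorem} \label{Handle}
Let $M$ be a closed simply connected manifold of dimension $2m+1 \geq 5$. If $M$ bounds a compact manifold built from handles of index at most $m+1$, then $\MinVol(M) = 0$.
\end{theorem}

\subsection{Examples}
In the following cases one can take $M' = M$ in Theorem \ref{Main}.

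\vskip.1in
\noindent $\bullet$ Dimension five:
\begin{theorem} \label{Five}
Every closed simply connected $5$-manifold has zero minimal volume.
\end{theorem}
\noindent This was proved in \cite{PP1} for spin manifolds and for many non-spin ones. The general non-spin case was left open there.

\vskip.1in
\noindent $\bullet$ Stein fillable manifolds. A Stein domain of real dimension $2m+2$ has a handle decomposition as in Theorem \ref{Handle}, so we have:
\begin{corollary} \label{Stein}
Every simply connected Stein fillable manifold of dimension at least five has zero minimal volume.
\end{corollary}

\vskip.1in
\noindent $\bullet$ Dimension seven. Bowden, Crowley and Stipsicz \cite{BCS} proved that every closed simply connected $7$-manifold with torsion-free $\pi_2$ is Stein fillable. Hence:
\begin{corollary} \label{Seven}
Every closed simply connected $7$-manifold with $H_2(M;\ZZ)$ torsion-free has zero minimal volume.
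\end{corollary}

\subsection{Global minimization}
On all of the simply connected manifolds of zero minimal volume obtained above, $\cR_p = 0$ for every $p$. The infimum is never attained, since there is no flat metric. Likewise $\inf \int |Ric|^{n/2} dV = 0$. Thus an Einstein metric with non-zero scalar curvature on one of these manifolds is never a global minimizer of this functional, even when it is a strict local minimizer by the results of \cite{GV}.

We do not settle the question of Paternain and Petean in full. Outside the cases above, we do not know whether $M$ itself collapses. The map $f$ which we construct usually has degree greater than one, and Theorem \ref{Main} leaves open the possibility of a torsion obstruction.

\subsection{Methods and earlier work}
The metrics come from the theorem of Cheeger and Gromov on polarized structures \cite{CG}. That such structures survive connected sum in odd dimensions is due to Soma \cite{Soma} and Gromov \cite[Appendix 2]{Gromov}; this is the case $k = 0$ of Lemma \ref{standard}. Further constructions appear in \cite{PP1, PP2, Torres}. The plan of combining a surgery theorem with a bordism argument is that of Petean's work on scalar curvature \cite{Petean}, and was proposed for collapse in \cite{PP2}.

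The difficulty with repeated surgery is that each sphere has to pass through the structure created by the previous ones. We avoid this by pushing all earlier surgeries into a submanifold of codimension two and using induction on the dimension. The other ingredient is that every simply connected manifold of odd dimension is dominated by a circle bundle, compatibly with the tangent bundle. This comes from a fiberwise form of Goodwillie's theorem on the equivariant cohomology of free loop spaces \cite{Goodwillie}, which we read off from the model of Vigu\'e-Poirrier and Burghelea \cite{VB}.

\section{Circle structures}

All manifolds and actions are smooth, and corners are rounded without comment. By the \emph{Hopf action} on an odd-dimensional sphere we mean scalar multiplication on the unit sphere of a complex vector space.

\begin{definition} {\em
A \emph{circle structure} on a closed manifold $M$ is a finite open cover $\{U_i\}$, together with a circle action on each $U_i$, with the following property. For each non-empty set $I$ of indices, the intersection $U_I = \bigcap_{i \in I} U_i$ is invariant under the circles indexed by $I$, these commute on $U_I$, and the resulting action of the torus $T^I$ on $U_I$ is locally free.}
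\end{definition}

We may assume that each circle acts effectively on each component of its domain. A circle structure is a polarized $\mathcal{F}$-structure of positive rank, so the following applies.

\begin{theorem}[{\cite[Section 3]{CG}}] \label{CGthm}
A closed manifold with a circle structure has zero minimal volume.
\end{theorem}

All of our theorems are proved by constructing circle structures.

\begin{definition} {\em
A \emph{page} of a circle structure is a manifold $B$ with an open embedding $B \times S^1 \subset M$, each component of which lies in one of the sets $U_i$ and meets no other, and on which the circle acts by rotating the second factor.

A framed $k$-sphere is \emph{standard} if it is of the form $S^k \times D^{q-1} \times J$, where $k + q = n$, $S^k \times D^{q-1}$ is embedded in a page, and $J \subset S^1$ is an arc. A framed link is \emph{standard} if its components are standard and the sets $S^k \times D^{q-1} \times S^1$ are disjoint.}
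\end{definition}

\begin{lemma} \label{standard}
Let $n$ be odd. Surgery on a standard framed link, whose components have codimension $q \geq 2$, yields a manifold with a circle structure. The structure is unchanged outside the sets $S^k \times D^{q-1} \times S^1$.
\end{lemma}

\begin{proof}
It suffices to treat one sphere. Let $Y$ be $D^{q-1} \times S^1$ with a small round open ball about $(0,1)$ removed. Surgery replaces $S^k \times D^{q-1} \times S^1$ by
\begin{align} \label{Omega}
\Omega = (S^k \times Y) \cup_{S^k \times S^{q-1}} (D^{k+1} \times S^{q-1}).
\end{align}
We retain the old circle outside $\Omega$ and on a collar of $\partial \Omega$.

If $k$ is odd, then so is $q-1$. Use the Hopf action of $S^k$ on the interior of $S^k \times Y$, and the Hopf action of $S^{q-1}$ on a small invariant neighborhood of $D^{k+1} \times S^{q-1}$.

If $k$ is even, then so is $q-1$. Write
\begin{align} \label{axis}
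D^{k+1} \subset \CC^{k/2} \oplus \RR, \quad D^{q-1} \subset \CC^{(q-1)/2}, \quad S^{q-1} \subset \CC^{(q-1)/2} \oplus \RR,
\end{align}
and let a circle $\sigma$ act on $\Omega$ by scalar multiplication on all of the complex coordinates. On the collar of $\partial \Omega$, this action and the old one generate a free $T^2$-action. The action $\sigma$ is free off its fixed set, which is a closed $1$-manifold in the interior of $\Omega$. Complex bundles over a circle are trivial, so each fixed circle has a tubular neighborhood $S^1 \times D^{n-1}$ on which $\sigma$ acts through the second factor. Use $\sigma$ on the interior of $\Omega$ minus the fixed set, and rotation of the first factor on the interior of each of these tubes.
\end{proof}

The next lemma is our way of creating new pages.

\begin{lemma} \label{insert}
Let $G \times D^l \subset M$ be a compact domain, $l \geq 2$. Suppose that each $U_i$ meets it in an invariant set of the form $G_i \times D^l$, on which the circle acts through the first factor. Let $G_0 \subset \Int G$ be a compact domain which meets each $G_i$ in an invariant set. Then the circle structure can be changed inside $G \times D^l$ so that $\Int (G_0 \times D^{l-1})$ is a page, for some embedded disc $D^{l-1} \subset D^l$.
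\end{lemma}

\begin{proof}
Embed $S^1 \times D^{l-1}_2$ in $\Int D^l$, where the subscript is the radius. Add the interior of $G \times S^1 \times D^{l-1}_2$ to the cover, with the action which rotates the middle factor, and delete $G_0 \times S^1 \times D^{l-1}_1$ from every $U_i$.
\end{proof}

\section{Surgery below the middle dimension}

\subsection{Splitting off a disc}
Let $N \times D^r \subset X$ be a tubular neighborhood of a closed submanifold, and let $Z$ be a cobordism from $N$ to $N'$. Attaching $Z \times D^r$ to $X \times [0,1]$ along $N \times D^r \times \{1\}$ gives a cobordism $W_Z$ from $X$ to
\begin{align} \label{XZ}
X_Z = \big( X \setminus (N \times \Int D^r) \big) \cup (Z \times S^{r-1}) \cup (N' \times D^r).
\end{align}
Note that $W_Z \simeq X \cup_N Z$. We allow $X = N = \varnothing$, in which case $W_Z = Z \times D^r$. The following is a standard general position argument.

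\begin{lemma} \label{split}
Suppose that $r \geq 1$, $\dim N \geq 2j-1$, and $N \to X$ is $(j-1)$-connected. Then any cobordism obtained from $X$ by attaching handles of index at most $j$ is of the form $W_Z$, where $Z$ is obtained from $N$ by attaching handles of the same indices.
\end{lemma}

\begin{proof}
Order the handles by index. There is nothing to prove for $0$-handles. Suppose that the handles of index at most $k$ form $W_Z$, where $k \leq j-1$. The map $Z \to W_Z$ is $k$-connected. Turning the handles upside down, we see that $N' \to Z$ and $X_Z \to W_Z$ are $(k+1)$-connected. Therefore the attaching spheres of the $(k+1)$-handles are homotopic in $X_Z$ to spheres in $N'$. These may be taken disjoint and embedded, since $2k < \dim N'$. The two links are then isotopic, since $2k+2 \leq \dim X$.

The normal bundle of each sphere in $N'$ has rank $a \geq k+1$, and $O(a+r)/O(a)$ is $k$-connected. So the given framing is homotopic to the product of a framing in $N'$ with that of $D^r$. Hence each $(k+1)$-handle is the product of $D^r$ with a handle attached to $Z$.
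\end{proof}

\begin{lemma} \label{V}
A closed manifold $Q$ of dimension $2m \geq 2$ contains a closed submanifold $V$ of codimension two, with trivial normal bundle, such that $V \to Q$ is $(m-1)$-connected.
\end{lemma}

\begin{proof}
By Lemma \ref{split}, the handles of $Q$ of index at most $m-1$ form a product $Z \times D^1$, where $Z^{2m-1}$ has handles of the same indices. Both $\partial Z \to Z$ and $Z \to Q$ are $(m-1)$-connected, so we may take $V = \partial Z \times \{0\}$.
\end{proof}

\begin{proposition} \label{book}
Let $X \to Q$ be a principal circle bundle over a closed, possibly empty, manifold. Let $N \times D^2 \subset X$ be the preimage of a tubular neighborhood $V \times D^2 \subset Q$, with the circle acting through $N$. If $Z$ is a cobordism from $N$ to a manifold $N'$ which has a circle structure, then $X_Z$ has a circle structure for which $\Int Z$ is a page.
\end{proposition}

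\begin{proof}
Extend the invariant neighborhood to $N \times \{ |z| < 2 \}$. Use the given action on $X \setminus (N \times D^2)$. Use rotation of $z$ on
\begin{align*}
\big( N \times \{ 1 \leq |z| < 2 \} \big) \cup (Z \times S^1) \cup \big( N' \times \{ 1/3 < |z| \leq 1 \} \big),
\end{align*}
and the circle structure of $N'$ on $N' \times \{ |z| < 2/3 \}$.
\end{proof}

We emphasize that the structure on $N'$ need have no relation to the action on $X$.

\subsection{The surgery theorem}

\begin{proof}[Proof of Theorem \ref{Sub}]
We show that $M$ has a circle structure, by induction on $m$. For $m = 0$ there are no surgeries. For $m \geq 1$, choose $V \subset X/S^1$ as in Lemma \ref{V}, and let $N \subset X$ be its preimage. Then $N \to X$ is $(m-1)$-connected.

The trace of the surgeries has handles of index at most $m$, which we order by index. By Lemma \ref{split}, those of index at most $m-1$ form a cobordism $W_Z$, with $r = 2$. The manifold $N'$ is obtained from the circle bundle $N^{2m-1}$ by surgeries on spheres of dimension at most $m-2$, so it has a circle structure by induction. By Proposition \ref{book}, $X_Z$ has a circle structure with page $\Int Z$.

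The remaining surgeries are on a framed link of $(m-1)$-spheres in $X_Z$. Since $Z \to W_Z$ is $(m-1)$-connected and $X_Z \to W_Z$ is $(m+2)$-connected, these spheres are homotopic into $Z \times \{1\}$. As $\dim Z = 2m$, the argument of Lemma \ref{split} shows that the framed link is isotopic to a standard one. Now apply Lemma \ref{standard}.
\end{proof}

\section{Surgery in the middle dimension}

Throughout this section $n = 2m+1 \geq 5$.

\subsection{Walls}
By a \emph{wall} we mean an embedded collar $H \times [-1,1]$, where $H$ is a closed manifold with a $T^2$-action, which meets exactly two of the sets $U_i$. We require that it meet them in $H \times [-1,1/2)$ and $H \times (-1/2,1]$, and that their circles act as the two factors of $T^2$. All of the overlaps created in Lemma \ref{standard} can be taken to lie in walls. The same is true in Proposition \ref{book} outside $N' \times D^2$, and in Lemma \ref{insert} when $G = G_0$ is closed and only one $U_i$ is present.

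\begin{lemma} \label{straight}
Let $S$ be an embedded $m$-sphere in a page $B$, and choose any framing of $S \times \{1\}$ in $B \times S^1$. Then the circle structure can be changed in an arbitrarily small neighborhood of $S \times S^1$ so that the framed sphere is isotopic, within this neighborhood, to a standard one. The new overlaps lie in walls.
\end{lemma}

\begin{proof}
Let $\nu$ be the normal bundle of $S$ in $B$. The framing identifies $\nu \oplus \RR$ with $S^m \times \RR^{m+1}$. The unit vector of the summand $\RR$ defines a map $\gamma : S^m \to S^m$, and $\nu = \gamma^* TS^m$. Any homotopy of $\gamma$ is covered by a homotopy of the framing. If $j = \deg \gamma$ is zero, we may take $\gamma$ constant, and then the sphere is standard.

Suppose that $j \neq 0$. Write a point of $\RR^{m+1}$ as $(z_1, z_2, \dots)$, with one additional real coordinate if $m$ is even. We may take $\gamma$ to be the normalization of the map which replaces $z_1$ by $z_1^j$ (by $\bar{z}_1^{|j|}$ if $j < 0$) and fixes the other coordinates. This map is equivariant for the linear circle actions with weights $(1,1,\dots,1)$ and $(j,1,\dots,1)$. We obtain an action $\sigma$ on the disc bundle $D(\nu) \subset B$. It has no fixed points if $m$ is odd, and two fixed points if $m$ is even.

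Use $\sigma$ on the interior of $D(\nu) \times S^1$ minus thin tubes about the fixed circles. Retain the old circle outside $D(\nu) \times S^1$, on a collar of its boundary, and on slightly thicker tubes. This is again a circle structure.

The framing gives an invariant neighborhood $S^m \times D^{m+1}$ of $S \times \{1\}$, on which $\sigma$ acts diagonally. A principal orbit in $D^{m+1}$ has an invariant neighborhood $S^1 \times D^m$, with trivial action on $D^m$. If the tubes are thin enough, they miss $S^m \times S^1 \times D^m$. Apply Lemma \ref{insert} with $G = G_0 = S^m \times S^1$. The new page contains a parallel copy $S^m \times \{pt\}$ of our sphere, and this is standard with the product framing.
\end{proof}

\begin{lemma} \label{curves}
Let $M$ be an orientable $n$-manifold with a circle structure, and let $\Gamma \subset M$ be a framed link of circles which meets the overlaps only inside walls. Then surgery on $\Gamma$ yields a manifold with a circle structure.
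\end{lemma}

\begin{proof}
The non-principal orbits of each action form a set of codimension at least two. After an isotopy we may therefore assume the following. The link meets the walls in segments $\{p\} \times [-1,1]$, where the points $p$ lie on distinct principal $T^2$-orbits $O_p$. The rest of the link lies in the free parts of the circle actions, and projects to disjoint embedded curves in their orbit spaces, which have dimension at least four. A component which meets no wall is then isotopic to a standard one, and we leave it alone.

Each remaining arc projects to an arc whose ends lie on two of the circles $(O_p \times \{\pm 1\})/S^1$. Thicken it to a narrow band attached to these circles. Let $G_0$ be the union of the sets $O_p \times [-1,1]$ with the preimages of the bands. This is a compact $3$-manifold, invariant under the circles of the structure, which contains the components in question in its interior.

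The normal bundle of $O_p \times [-1,1]$ has an invariant trivialization. These trivializations extend over the normal bundle of each band in the orbit space, after giving the band a half twist if the orientations at its ends disagree. Hence a slight enlargement $G$ of $G_0$ has a neighborhood $G \times D^{n-3}$ to which Lemma \ref{insert} applies.

After this change, $\Gamma$ is isotopic into a page. Its normal bundle in the page is orientable of rank $n-2 \geq 3$, so its framing is homotopic to a standard one. Apply Lemma \ref{standard}.
\end{proof}

\subsection{Dimension five}

\begin{proof}[Proof of Theorem \ref{Five}]
By Barden \cite{Barden}, a closed simply connected $5$-manifold is determined by $H_2$ together with $w_2 : H_2 \to \ZZ/2$. The torsion of $H_2$ has the form $A \oplus A$ or $A \oplus A \oplus \ZZ/2$. Every such manifold is a connected sum of copies of $S^5$, the two $S^3$-bundles over $S^2$, the manifold $SU(3)/SO(3)$, and manifolds with $H_2 = (\ZZ/k)^2$, which are either spin, or non-spin with $k$ even.

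By the case of $0$-spheres in Lemma \ref{standard}, it suffices to find a circle structure with a non-empty page on each summand. On $S^5$ we have the Hopf action. The circle $\operatorname{diag}(\lambda, \lambda, \lambda^{-2})$ is not conjugate to a subgroup of $SO(3)$, so it acts on $SU(3)/SO(3)$ without fixed points.

Let $P$ be the disc bundle over $S^2$ with Euler number $0$ or $1$, and let $e$ generate $H_2(P)$. The two $S^3$-bundles are the manifolds $X = \partial (P \times D^2)$. By Proposition \ref{book}, each has a circle structure with page $\Int P$.

In the spin case, $e$ is represented by a standard sphere. In the non-spin case, $P$ is a punctured $\CP^2$, and a conic is an embedded sphere in the page representing $2e$. Its normal bundle in $X$ is trivial, since $w_2(2e) = 0$, so we can make it standard by Lemma \ref{straight}. Tubing together parallel copies in the page, we represent $ke$ by a standard sphere $S$, for every $k \geq 2$ in the spin case and every even $k \geq 2$ in the non-spin case.

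Let $M$ be the result of surgery on $S$. It has a circle structure with a non-empty page, it is simply connected, and it is spin if and only if $X$ is. The exact sequence of the pair $(X, X \setminus S)$ gives $H_2(X \setminus S) = \ZZ \oplus \ZZ/k$, and $H_2(M)$ is the quotient by an element whose first coordinate is $k$. So $H_2(M)$ has order $k^2$ and is generated by two elements. A group of the form $A \oplus A \oplus \ZZ/2$ does not have square order, hence $H_2(M) = (\ZZ/k)^2$.
\end{proof}

\subsection{Boundaries of handlebodies}

\begin{proof}[Proof of Theorem \ref{Handle}]
We show that $M$ has a circle structure, by induction on $m$. The case $m = 2$ has just been done, so let $m \geq 3$. Write $M = \partial W$, and let $W_0 \subset \Int W$ be the union of the handles of index at most $m$. By Lemma \ref{split}, $W_0 = P \times D^2$, where $P^{2m}$ has handles of index at most $m$. The manifolds $W$, $P$ and $\partial P$ are simply connected.

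\vskip.05in
\noindent \emph{Step 1: the choice of $P$.} The $m$-handles of $P$ are attached along a framed link of $(m-1)$-spheres. We may pass one component through another, or change a framing by the clutching function of $TS^m$. Neither move affects $P \times D^2$: the first becomes an isotopy, and the clutching function is trivial in $\pi_{m-1}(SO(m+1))$.

These moves add to the intersection form of $P$ the restriction of an arbitrary alternating ($m$ odd) or even symmetric ($m$ even) form on the chain group $C_m(P)$. Since $H_m(P)$ is a direct summand of $C_m(P)$, we can arrange that
\begin{align} \label{ell}
x \cdot y = \ell(x) \ell(y)
\end{align}
for a homomorphism $\ell : H_m(P) \to \ZZ$. Here $\ell = 0$ if $m$ is odd, and $\ell$ is any lift of $x \mapsto x \cdot x \bmod 2$ if $m$ is even. By induction $\partial P$ has a circle structure. By Proposition \ref{book}, $\partial W_0$ has one with page $\Int P$.

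\vskip.05in
\noindent \emph{Step 2: the attaching spheres.} After handle slides, $\ell$ vanishes on the attaching spheres of all but at most one of the $(m+1)$-handles of $W$. Since $\pi_m(P) \cong \pi_m(\partial W_0)$, these spheres are homotopic into the page. By \eqref{ell}, distinct ones have zero intersection number there. By the Whitney trick they are homotopic to disjoint embedded spheres $S_i \subset \Int P$.

The two links need not be isotopic. However, the cores of the handles together with the homotopies give, after perturbation, immersed discs $\Delta_i \to W \setminus \Int W_0$ bounded by the $S_i$, which have only transverse double points. Let $W_1$ be the union of $W_0$ with a regular neighborhood of these discs. Thus $W_1$ is obtained from $W_0$ by attaching handles $\Delta_i \times D^{m+1}$ along the $S_i$, and plumbing them at the double points.

\vskip.05in
\noindent \emph{Step 3: a circle structure on $\partial W_1$.} By Lemma \ref{straight} we may assume that the framed link $\bigcup S_i$ is standard. Then $\partial W_1$ is obtained from $\partial W_0$ as follows. Insert a copy $\Omega_i$ of \eqref{Omega} for each sphere, with $k = m$ and $q = m+1$. From the core disc in $D^{m+1} \times S^m \subset \Omega_i$, remove a small open disc about each preimage of a double point. Finally, identify the resulting boundary components $S^m \times S^m$ in pairs, by maps
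\begin{align} \label{swap}
(x,y) \mapsto (Ay, A'x), \qquad A, A' \in O(m+1).
\end{align}

If $m$ is odd, we use the actions from Lemma \ref{standard}. The two circles which meet along each copy of $S^m \times S^m$ act freely on different factors, so they can be extended across it to form a wall.

If $m$ is even, center the small discs on the real axis of $D^{m+1}$ in \eqref{axis}. After an isotopy, each of $A$ and $A'$ is either the identity or the reflection which reverses the real axis. Then \eqref{swap} commutes with $\sigma$, so $\sigma$ acts on the union of the modified pieces $\Omega_i$. It is again free off a closed $1$-dimensional fixed set, which we treat as in Lemma \ref{standard}.

In either case $\partial W_1$ has a circle structure whose overlaps outside $\partial P \times D^2$ lie in walls.

\vskip.05in
\noindent \emph{Step 4: recovering $M$.} Up to homotopy, $W_1$ is the wedge of one circle for each double point with a complex which maps to $W$ by a homotopy equivalence. Represent these circles by a link $\Gamma \subset \partial W_1$. By general position $W \setminus \Int W_1$ is simply connected, and $\Gamma$ bounds disjoint embedded discs there.

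Adding neighborhoods of these discs to $W_1$ gives a simply connected manifold $W_2 \subset \Int W$, with simply connected boundary, for which $W_2 \to W$ is a homology equivalence. Then $W \setminus \Int W_2$ is a simply connected $h$-cobordism, so $M \cong \partial W_2$. Therefore $M$ is obtained from $\partial W_1$ by surgery on $\Gamma$. Since $\partial P$ has codimension two, we can push $\Gamma$ off $\partial P \times D^2$, and Lemma \ref{curves} completes the proof.
\end{proof}

\section{Domination by circle bundles}

For the rest of the paper, $M$ is closed and simply connected of dimension $n = 2m+1 \geq 7$. Homology and cohomology have rational coefficients unless otherwise stated. The aim of this section is the following.

\begin{proposition} \label{dom}
There are a principal circle bundle $\pi : X \to Q$ over a closed connected oriented $2m$-manifold, and a map $f : X \to M$ of non-zero degree, such that $TX$ is stably isomorphic to $f^*TM$ and
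\begin{align} \label{contain}
\pi^* H^m(Q) \subset f^* H^m(M).
\end{align}
\end{proposition}

\subsection{Normal maps}
We first recall some facts from surgery theory. Let $\mathcal{Y}$ be a simply connected complex of finite type with an oriented stable vector bundle $\xi$. A \emph{normal map} is a map $\phi : Y \to \mathcal{Y}$ from a compact non-empty manifold, together with a stable isomorphism $TY \cong \phi^* \xi$. No condition is placed on the degree.

\vskip.05in
\noindent (S1) Every class in $H_*(\mathcal{Y})$ has a non-zero multiple which is represented by a normal map from a closed manifold. This follows from the Pontryagin-Thom construction and the rational Hurewicz theorem.

\vskip.05in
\noindent (S2) If $Y$ is closed and $2j \leq \dim Y$, there is a normal cobordism starting from $Y$, with handles of index between $1$ and $j$, such that the maps to $\mathcal{Y}$ from the cobordism and from its other end are $j$-connected \cite[Theorem 1.2]{Wall}.

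\vskip.05in
\noindent (S3) Let $Y$ be simply connected of dimension $2m \geq 6$, possibly with boundary. Suppose that the images in $H_m(Y)$ of $x_1, \dots, x_r \in \pi_{m+1}(\phi)$ span an isotropic subspace. Then the classes $2x_i$, together with any finite set of classes in $\pi_m(\phi)$, are represented by disjoint framed embedded spheres on which normal surgery can be performed. Indeed, all intersection and self-intersection numbers of the $2x_i$ vanish, and for the $(m-1)$-spheres general position suffices \cite[Theorems 1.1 and 5.2]{Wall}.

\subsection{The fiberwise loop space}
Factor the classifying map of $TM$ as $M \to \cB \to BSO$, where $M \to \cB$ is $3$-connected and $\pi_i(\cB) \cong \pi_i(BSO)$ for $i \geq 3$. The rational homotopy of $\cB$ lies in even degrees, so $\cP = H^*(\cB)$ is a polynomial algebra on generators of even degree. Replace $M \to \cB$ by a fibration. Its fiber is $2$-connected.

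Let $L$ be the space of free loops in $M$ which are contained in a fiber. The circle acts on $L$ by rotating loops, and we set $\cL = L \times_{S^1} ES^1$. This space fibers over $\cB \times BS^1$, and it is simply connected and of finite type. We equip it with the stable bundle $\xi$ pulled back from $\cB$, and write $u \in H^2(\cL)$ for the Euler class of the circle bundle $L \times ES^1 \to \cL$.

A normal map $Q \to \cL$ determines, by pullback, a circle bundle $\pi : X \to Q$ with a map $X \to L$. Evaluating loops at $1$, we obtain $f : X \to M$. The composite $X \to M \to \cB$ factors through $Q$, so stably
\begin{align} \label{tang}
TX \cong \pi^* TQ \cong f^*TM.
\end{align}

We use the theorem of Vigu\'e-Poirrier and Burghelea \cite{VB}. Let $(\Lambda A, d)$ be a Sullivan model of a simply connected space of finite type. Let $\bar{A}$ be a copy of $A$ with degrees lowered by one, let $s$ be the derivation with $sa = \bar{a}$ and $s\bar{a} = 0$, and extend $d$ so that $ds + sd = 0$. Then
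\begin{align*}
\big( \Lambda A \otimes \Lambda \bar{A} \otimes \QQ[u], \ d + us \big)
\end{align*}
is a natural model for the Borel construction of the free loop space. Setting $u = 0$ gives the free loop space, the subalgebra $\Lambda A$ of this quotient corresponds to evaluation, and setting $\bar{A} = 0$ corresponds to restriction to the constant loops.

Now let $(\cP \otimes \Lambda E, d)$ be a relative Sullivan model of $M \to \cB$. The space $\cL$ is the pullback of $LM \times_{S^1} ES^1$ over the constant loops in $L\cB \times_{S^1} ES^1$, where $LM$ and $L\cB$ are the free loop spaces. All of these spaces are nilpotent, so $\cL$ has the model
\begin{align} \label{model}
\big( \cP \otimes \Lambda E \otimes \Lambda \bar{E} \otimes \QQ[u], \ D = d + us \big), \qquad s(\cP) = 0.
\end{align}
Give $\bar{E}$ weight $1$, give $u$ weight $-1$, and give $\cP$ and $E$ weight $0$. The differential preserves weight, so there is a multiplicative grading $H^*(\cL) = \bigoplus_{w \in \ZZ} H^*_w$.

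\begin{lemma} \label{weights}
$(i)$ $H^*_{-i} = u^i \cP$ for $i \geq 0$, and $H^*_{\leq 0}$ is the polynomial ring $\cP[u]$.

\noindent $(ii)$ There is a normal map $Q_0 \to \cL$ from a closed $2m$-manifold such that $[Q_0]$ annihilates $H^{2m}_w$ for all $w \neq 1$, and the associated map to $M$ has non-zero degree.
\end{lemma}

\begin{proof}
The weight zero part of \eqref{model} is the free graded commutative $\cP$-algebra on $E$ and $u\bar{E}$. Since $De = de + u\bar{e}$ for $e \in E$, it is also free on $E$ and $DE$. Its cohomology is therefore $\cP$. Multiplication by $u^i$ is an isomorphism from this complex onto the part of weight $-i$, which proves $(i)$.

Let $\omega \in \cP \otimes \Lambda E$ represent the generator of $H^n(M)$. Its class in $H^n(L)$ is non-zero, because evaluation has a section. It has weight zero, and $H^n_0 = \cP^n = 0$ since $n$ is odd. So it is not pulled back from $\cL$. By the Gysin sequence, its integral over the fibers,
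\begin{align*}
\pm [s\omega] \in H^{2m}_1,
\end{align*}
is non-zero. Choose a homology class which pairs non-trivially with $[s\omega]$ and annihilates all other weights, and represent a multiple of it by (S1). The degree of the associated map to $M$ is $\pm \langle [s\omega], [Q_0] \rangle$.
\end{proof}

\subsection{The middle cohomology of the base}

\begin{proof}[Proof of Proposition \ref{dom}]
Let $\beta_1, \dots, \beta_r$ be a basis of $U = H^m_{\leq 0}$. Note that $r = 0$ if $m$ is odd, so that $m \geq 4$ whenever $r > 0$. By Lemma \ref{weights}, the classes $u\beta_j$ are linearly independent in $H^{m+2}_{<0}$. Choose normal maps $C_i \to \cL$ from closed $(m+2)$-manifolds such that $[C_i]$ annihilates $H^{m+2}_{\geq 0}$, and $\langle u\beta_j, [C_i] \rangle \neq 0$ exactly when $i = j$. Put
\begin{align*}
\cL' = \cL \times (S^{m-2})^r, \qquad Q_1 = Q_0 \sqcup \bigsqcup_{i=1}^r \, (C_i \times S^{m-2}).
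\end{align*}
There is a normal map $Q_1 \to \cL'$ whose $i$-th sphere coordinate is the projection on $C_i \times S^{m-2}$ and is constant on the other components. Let $z_i \in H^{m-2}(\cL')$ be the class of the $i$-th sphere.

Consider the form $\langle \alpha \alpha', [Q_1] \rangle$ on $H^m(\cL')$. We have $H^m(\cL') = U \oplus I$, where $I$ is spanned by $H^m_{>0}$ and the multiples of the $z_i$. We claim that $U$ and $I$ are both isotropic. On $Q_0$ this follows from the weights. On $C_i \times S^{m-2}$, a product can only contribute if it contains $z_i$ exactly once. The only case to check is thus $\alpha \cdot z_i \eta$, with $\alpha \in H^m_{>0}$ and $\eta \in H^2(\cL)$. The weights in $H^2(\cL)$ are at least $-1$, so $\alpha \eta \in H^{m+2}_{\geq 0}$, and this vanishes on $C_i$.

Furthermore, $\beta_j$ pairs non-trivially with $uz_i$ exactly when $i = j$. Hence the form is non-degenerate and hyperbolic on
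\begin{align*}
F = U \oplus \operatorname{span} \{ uz_1, \dots, uz_r \},
\end{align*}
and every class orthogonal to $F$ lies in $I$.

By (S2), $Q_1$ is normally cobordant to an $m$-connected map $Q_2 \to \cL'$. We regard $H^m(\cL')$ as a subspace of $H^m(Q_2)$. The Pontryagin numbers of $Q_1$ vanish: on $Q_0$ they have weight zero, and the other components bound. So the intersection form of $Q_2$ is either alternating, or unimodular of signature zero. In both cases it is hyperbolic over $\QQ$, and by Witt cancellation so is its restriction to $F^\perp \subset H^m(Q_2)$.

The subspace $F^\perp \cap H^m(\cL') \subset I$ is isotropic. Extend it to a Lagrangian subspace $J$ of $F^\perp$. Then $J$ is orthogonal to all of $H^m(\cL')$, so its Poincar\'e dual maps to zero in $H_m(\cL')$. By the Hurewicz theorem and (S3), we can perform normal surgery on spheres which represent a basis of this dual subspace. Let $Q \to \cL'$ be the result.

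Since these classes are independent, $b_m(Q) = b_m(Q_2) - 2 \dim J = \dim F$. The form on $H^m(\cL')$ is a cobordism invariant, so $F$ still injects into $H^m(Q)$. Therefore $H^m(Q) = F$.

Let $\pi : X \to Q$ and $f : X \to M$ be the associated circle bundle and map. The degree of $f$ depends only on the class of $Q$ in $H_{2m}(\cL)$, which equals that of $Q_0$. So it is non-zero. Finally, $\pi^* u = 0$, and $F$ is spanned by $\cP^m$ and multiples of $u$. Classes in $\cP^m$ pull back to $X$ through $M$, and this proves \eqref{contain}. The statement about tangent bundles is \eqref{tang}.
\end{proof}

\section{Rational homotopy equivalences}

\begin{proof}[Proof of Theorem \ref{Main}]
For $n = 5$ this follows from Theorem \ref{Five}, so let $m \geq 3$. Take $\pi : X \to Q$ and $f : X \to M$ as in Proposition \ref{dom}, and regard $f$ as a normal map with $\xi = TM$. Choose $V \subset Q$ as in Lemma \ref{V} and put $N = \pi^{-1}(V)$. We first claim that
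\begin{align} \label{carry}
\ker \big( f_* : H_m(X) \to H_m(M) \big) \subset \operatorname{im} \big( H_m(N) \to H_m(X) \big).
\end{align}
Indeed, by \eqref{contain} a class in this kernel maps to zero in $H_m(Q)$. By the Gysin sequence it is represented by the preimage of an $(m-1)$-cycle in $Q$, and this cycle can be taken in $V$.

\vskip.05in
\noindent \emph{Step 1: surgery on $N$.} The restriction of $f$ to $N^{2m-1}$ is a normal map. By (S2) there is a normal cobordism $Z$ from $N$ to a manifold $N'$, with handles of index at most $m-1$, such that $Z \to M$ is $(m-1)$-connected. In particular $Z$ is simply connected. By the proof of Theorem \ref{Sub}, $N'$ has a circle structure. By Proposition \ref{book}, $X_Z$ has a circle structure with page $\Int Z$.

The normal map $f$ extends over $W = W_Z \simeq X \cup_N Z$. The pair $(W,Z)$ is $(m-1)$-connected, and hence so is $W \to M$. Since $W$ is obtained from $X$ by attaching handles of index at most $m-1$, we have $H_m(X) \cong H_m(W)$, and $X_Z \to W$ is $(m+2)$-connected.

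\vskip.05in
\noindent \emph{Step 2: the remaining kernels.} As $f$ has non-zero degree, $H_*(W) \to H_*(M)$ is onto. Write
\begin{align*}
K_j = \ker \big( H_j(W) \to H_j(M) \big) \cong H_{j+1}(M,W),
\end{align*}
using mapping cylinders to regard maps as inclusions. Then $K_j = 0$ for $j \leq m-2$. The pair $(M,W)$ is $(m-1)$-connected and $W$ is simply connected, so the Hurewicz map $\pi_{j+1}(M,W) \to H_{j+1}(M,W;\ZZ)$ is onto for $j = m-1$ and for $j = m$. Consider the exact sequence
\begin{align*}
\pi_{j+1}(M,Z) \to \pi_{j+1}(M,W) \to \pi_j(W,Z).
\end{align*}
For $j = m-1$ the last group is zero. For $j = m$ it equals $H_m(W,Z;\ZZ)$, and the second map is rationally zero by \eqref{carry}. Therefore, for $j = m-1$ and $j = m$, we can choose elements of $\pi_{j+1}(M,Z)$ which map to a basis of $K_j$.

The intersection form of $Z^{2m}$ vanishes, because $H_m(Z)$ is the image of $H_m(N)$ and $N \subset \partial Z$. By (S3), after doubling those with $j = m$, all of the chosen elements are represented by disjoint framed embedded spheres in $\Int Z$. Their products with an arc of $S^1$ form a standard framed link in $X_Z$. Let $f' : M' \to M$ be the result of normal surgery on this link. By Lemma \ref{standard} and Theorem \ref{CGthm}, $\MinVol(M') = 0$.

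\vskip.05in
\noindent \emph{Step 3: the homology of $M'$.} The map $f'$ is again an $(m-1)$-connected normal map of non-zero degree, and $M'$ is simply connected. In dimension $2m+1$, surgery on a $j$-sphere with $j \leq m$ and non-zero rational homology class has the following effect: it divides $H_j$ by that class, and leaves $H_i$ unchanged for the other $i \leq m$. For $j < m$ this is immediate from the trace of the surgery, and for $j = m$ see \cite[Section 5]{KM}. Our spheres represent bases of $K_{m-1}$ and $K_m$, so $b_i(M') = b_i(M)$ for $i \leq m$. By Poincar\'e duality this holds for all $i$.

A map of non-zero degree is onto in rational homology. Hence $f'$ is a rational homology isomorphism between simply connected manifolds, that is, a rational homotopy equivalence.
\end{proof}

\begin{thebibliography}{BCS14}

\bibitem[Bar65]{Barden} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. (2) \textbf{82} (1965), 365--385.

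\bibitem[Bar76]{Barge} J. Barge, \emph{Structures diff\'erentiables sur les types d'homotopie rationnelle simplement connexes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{9} (1976), 469--501.

\bibitem[BCS14]{BCS} J. Bowden, D. Crowley, and A. I. Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. (3) \textbf{109} (2014), 1363--1401.

\bibitem[CG86]{CG} J. Cheeger and M. Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. I}, J. Differential Geom. \textbf{23} (1986), 309--346.

\bibitem[Goo85]{Goodwillie} T. G. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985), 187--215.

\bibitem[Gro82]{Gromov} M. Gromov, \emph{Volume and bounded cohomology}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{56} (1982), 5--99.

\bibitem[GV15]{GV} M. J. Gursky and J. A. Viaclovsky, \emph{Rigidity and stability of Einstein metrics for quadratic curvature functionals}, J. Reine Angew. Math. \textbf{700} (2015), 37--91.

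\bibitem[KM63]{KM} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. (2) \textbf{77} (1963), 504--537.

\bibitem[PP03]{PP1} G. P. Paternain and J. Petean, \emph{Minimal entropy and collapsing with curvature bounded from below}, Invent. Math. \textbf{151} (2003), 415--450.

\bibitem[PP09]{PP2} G. P. Paternain and J. Petean, \emph{Collapsing manifolds obtained by Kummer-type constructions}, Trans. Amer. Math. Soc. \textbf{361} (2009), 4077--4090.

\bibitem[Pet00]{Petean} J. Petean, \emph{The Yamabe invariant of simply connected manifolds}, J. Reine Angew. Math. \textbf{523} (2000), 225--231.

\bibitem[Som81]{Soma} T. Soma, \emph{The Gromov invariant of links}, Invent. Math. \textbf{64} (1981), 445--454.

\bibitem[Sul77]{Sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{47} (1977), 269--331.

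\bibitem[Tor15]{Torres} R. Torres, \emph{Some examples of vanishing Yamabe invariant and minimal volume, and collapsing of inequivalent smoothings and PL-structures}, arXiv:1502.03731.

\bibitem[VB85]{VB} M. Vigu\'e-Poirrier and D. Burghelea, \emph{A model for cyclic homology and algebraic $K$-theory of $1$-connected topological spaces}, J. Differential Geom. \textbf{22} (1985), 243--253.

\bibitem[Wal99]{Wall} C. T. C. Wall, \emph{Surgery on compact manifolds}, second ed., Mathematical Surveys and Monographs, vol. 69, American Mathematical Society, 1999.

\end{thebibliography}

\end{document}
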